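# Stationarity Characterises Gibbs Measures Exactly on Recurrent Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the graphs on which reversible spin-flip dynamics can have only Gibbs stationary measures. Fix an infinite connected graph of bounded degree and any bounded finite-range potential. We prove that every stochastic Ising model for this potential has only Gibbs stationary measures if and only if the graph is recurrent. The result is quantitative: the largest possible stationary dissipation near a finite set is comparable to the electrical capacity of the set. On $\mathbb Z^d$, $d\ge3$, it gives non-Gibbs stationary measures for the nearest-neighbour Ising potential at every temperature. The flip rates in these examples are strictly positive but not translation invariant. Their minimum at $x$ can be of order $|x|^{-\alpha}$ for any $\alpha>2$, and we show that the exponent 2 is optimal.

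## 1 INTRODUCTION

Gibbs measures are usually studied through a spin-flip dynamics in detailed balance with the potential, called a stochastic Ising model. On a finite graph, the generator $\mathcal L$ characterises the Gibbs measure as the only solution of $\nu(\mathcal Lf)=0$ for all $f$. These equations involve no normalising constant, and they underlie Stein's method for spin systems (Bresler and Nagaraj, 2019; Reinert and Ross, 2019). On an infinite graph every Gibbs measure still solves them. Whether there are other solutions is a classical question; see Liggett (1985, Chapter IV).

Holley (1971) excluded other translation invariant solutions on $\mathbb Z^d$, and Shriver (2023) obtained an analogue for certain nonamenable groups. Without invariance, Holley and Stroock (1977) showed that all stationary measures are Gibbs on $\mathbb Z$ and $\mathbb Z^2$. Their argument has been extended to interacting diffusions (Fritz, 1982) and to more general reversible systems (Jahnel and Köppl, 2025), again in at most two dimensions. These results leave open whether the restriction on the dimension is necessary, and what replaces it on a general graph.

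Here we show that the deciding property is recurrence of simple random walk, whatever the potential. For one direction we apply the free energy method of Holley and Stroock to all level sets of a test function at once. This bounds dissipation by capacity. For the other direction we hide an almost conserved particle number in a single-flip dynamics and supply particles from infinity. The mechanism is familiar from symmetric exclusion, whose stationary measures correspond to bounded harmonic functions (Liggett, 1973). Our main tool there is a version of the moving particle lemma for site disorder (Quastel, 2006). Without disorder, Chen (2017) relates this lemma to effective resistance.

As in Liggett's definition, our rates are strictly positive and bounded above, but need not be bounded below uniformly in the site. The version of the question in which the rates must be translation invariant is not decided here.

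Section 2 reviews the models and defines dissipation. Section 3 constructs the dynamics for transient graphs, Section 4 states the results, and Section 5 gives examples. Complete proofs are in the Supplementary Material.

## 2 BACKGROUND

### 2.1 Gibbs Measures on Graphs

Let $G=(V,E)$ be an infinite connected graph with degrees at most $\Delta$, distance $d$ and balls $B(x,k)$. For $\sigma\in\Omega=\{0,1\}^V$, let $\sigma^x$ be $\sigma$ with the spin at $x$ flipped, and put $\nabla_xf(\sigma)=f(\sigma^x)-f(\sigma)$. A function is *local* if it depends on finitely many spins. The marginal of a law $\nu$ on a finite set $\Lambda$ is $\nu_\Lambda$.

A *potential* is a family $(\Phi_A)$, indexed by finite sets, where $\Phi_A$ depends only on the spins in $A$. The following assumption holds throughout.

**Assumption 1.** For some integer $r\ge1$, $\Phi_A=0$ whenever $\operatorname{diam}A>r$. Moreover $M:=\sup_x\sum_{A\ni x}2\|\Phi_A\|_\infty<\infty$.

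Write $\nabla_xH=\sum_{A\ni x}\nabla_x\Phi_A$, so that $|\nabla_xH|\le M$. A law $\nu$ is *Gibbs* if
$$\nu_\Lambda(\eta^x)=e^{-\nabla_xH(\eta)}\,\nu_\Lambda(\eta)$$
for all $x$, all finite $\Lambda\supset B(x,r)$ and all $\eta\in\{0,1\}^\Lambda$.

### 2.2 Stochastic Ising Models

**Definition 1.** A *stochastic Ising model* of range $R\ge r$ is a family of rates $c_x:\Omega\to(0,1]$, where $c_x$ depends only on the spins in $B(x,R)$ and
$$c_x(\sigma)=e^{-\nabla_xH(\sigma)}\,c_x(\sigma^x).\tag{1}$$

This is the finite-range case of the definition in Liggett (1985, Section IV.2). An example is the heat bath, with rates $b_x=(1+e^{\nabla_xH})^{-1}$.

The operator $\mathcal Lf=\sum_xc_x\nabla_xf$ generates a Feller process, whose law at time $t$ we denote by $\nu_t$. A law $\nu$ is stationary if and only if $\nu(\mathcal Lf)=0$ for all local $f$. Gibbs measures exist and are stationary (Liggett, 1985, Chapters I and IV).

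### 2.3 Capacity and Dissipation

For $\chi:V\to\mathbb R$ let $\mathcal E(\chi)=\sum_{xy\in E}(\chi(x)-\chi(y))^2$. The *capacity* of a finite nonempty set $W$ is
$$\operatorname{Cap}(W)=\inf\{\mathcal E(\chi):\chi\text{ finitely supported},\ 0\le\chi\le1,\ \chi=1\text{ on }W\}.$$
All these capacities vanish if $G$ is recurrent, and all are positive if $G$ is transient (Lyons and Peres, 2016, Chapter 2).

Let $\psi(a,b)=(a-b)\log(a/b)$, extended to $[0,\infty)^2$ by lower semicontinuity. This function is convex and homogeneous of degree one, hence subadditive. It satisfies
$$\psi(a,b)\ge\frac{(a-b)^2}{\max(a,b)},\qquad\psi(a,b)\ge4(\sqrt a-\sqrt b)^2.\tag{2}$$
For finite $\Lambda$, put $\Lambda^\circ=\{x:B(x,R)\subset\Lambda\}$ and $\partial\Lambda=\Lambda\setminus\Lambda^\circ$.

**Definition 2.** For $x\in\Lambda$ and $\eta\in\{0,1\}^\Lambda$, let $q_x(\eta)=\nu(c_x\mathbf 1\{\sigma_\Lambda=\eta\})$. The *dissipation* of $\nu$ at $x$, and in $\Lambda$, is
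$$D_x^\Lambda(\nu)=\sum_{\{\eta,\eta^x\}}\psi\big(q_x(\eta),q_x(\eta^x)\big),\qquad D(\Lambda;\nu)=\sum_{x\in\Lambda^\circ}D_x^\Lambda(\nu),$$
where the first sum is over unordered pairs.

By subadditivity, both quantities are nondecreasing in $\Lambda$. By Eq. (1), $\nu$ is Gibbs if and only if $D(\Lambda;\nu)=0$ for every finite $\Lambda$.

## 3 A CONSERVATION LAW from SINGLE FLIPS

**Cells.** Let $G'$ be a connected transient subgraph of $G$, possibly $G$ itself. Put $\ell=r+5$. Choose a maximal set $N$ of vertices of $G'$ whose pairwise distances in $G$ are at least $\ell$. Let $K$ be the graph on $N$ that joins $u$ and $v$ when $0<d(u,v)\le2\ell$. Its degrees are at most some $\Delta_K=\Delta_K(\Delta,r)$. We write $N[v]$ for the set consisting of $v$ and its neighbours in $K$.

Send each vertex $x$ of $G'$ to a nearest point $\iota(x)\in N$, so that $d(x,\iota(x))<\ell$. The map $\iota$ has bounded fibres and sends adjacent vertices to equal or adjacent ones. Hence $K$ is connected, and pulling test functions back along $\iota$ gives
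$$\operatorname{Cap}_{G'}(W)\le C(\Delta,r)\operatorname{Cap}_K(\iota(W)).\tag{3}$$
In particular $K$ is transient.

For each $v\in N$ choose three distinct sites $s_v,y_v^0,y_v^1\in B(v,2)$, called the *cell* of $v$. Different cells are at distance greater than $r$. Let $S$ be the union of the cells.

**Hidden Particles.** Define
$$j_v(\sigma)=\sum_{u\in N[v]}\sigma(s_u)\bmod2,\qquad\omega_v(\sigma)=\sigma\big(y_v^{j_v(\sigma)}\big).$$
We call $y_v^{j_v}$ the *selected* site of the cell and $y_v^{1-j_v}$ its *spare* site. The variable $\omega_v$ is read as the number of particles at $v$. A flip at $x$ changes the total number of particles by
$$\delta_x=\sum_{v\in N}\nabla_x\omega_v.$$
We have $|\delta_x|\le\Delta_K+1$ and $\delta_x(\sigma^x)=-\delta_x(\sigma)$, and $\delta_x=0$ for $x\notin S$. A flip at $s_u$ switches the selected sites of several cells at once, so it can move a particle without changing the total.

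**The Rates.** Choose $\varepsilon_x\in(0,1]$ for $x\in S$ with $\sum_{x\in S}\varepsilon_x<\infty$, and set
$$c_x(\sigma)=\begin{cases}b_x(\sigma)&\text{if }\delta_x(\sigma)=0,\\ \varepsilon_xb_x(\sigma)&\text{otherwise.}\end{cases}\tag{4}$$
The factor multiplying $b_x$ is the same at $\sigma$ and $\sigma^x$. Thus Eq. (4) defines a stochastic Ising model for the given potential, of range $R=4\ell+4$.

**A Test Function.** Let $h_v(\sigma)\in[-M,M]$ be the change in energy when the selected spin of cell $v$ goes from 0 to 1, with all other spins as in $\sigma$. For $\lambda\in\{0,1\}$ put $p_v^\lambda=(1+e^{h_v-\lambda})^{-1}$. There is $\gamma=\gamma(M)>0$ with
$$p_v^1-p_v^0\ge\gamma.\tag{5}$$
Since $j_v$ does not depend on the spins at $y_v^0$ and $y_v^1$, every Gibbs measure $\mu$ satisfies
$$\mu(\omega_v-p_v^0)=0.\tag{6}$$

## 4 STATIONARY MEASURES and CAPACITY

### 4.1 The Dichotomy

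**Theorem 1.** *Fix a potential satisfying Assumption 1.*

*(i) If $G$ is recurrent, every stationary measure of every stochastic Ising model for this potential is Gibbs.*

*(ii) If $G$ is transient, every model of the form (4) has a stationary measure that is not Gibbs.*

Each part follows from a quantitative estimate. Theorem 2 bounds dissipation by capacity and gives (i). Proposition 1 shows that particles supplied at infinity reach the cells, and gives (ii). Theorem 3 then shows that the capacity bound has the right order.

### 4.2 Quantitative Bounds

**Theorem 2.** *There is $C=C(\Delta,R,M)$ such that, for every stochastic Ising model of range $R$, every initial law and every finite nonempty $W$,*
$$\limsup_{T\to\infty}\frac1T\int_0^TD(W;\nu_t)\,dt\le C\operatorname{Cap}(W).$$
*In particular, $D(W;\nu)\le C\operatorname{Cap}(W)$ for stationary $\nu$.*

**Corollary 1.** *Let $G$ be recurrent. For every initial law and every weakly open set $\mathcal U$ containing the Gibbs measures, the set $\{t:\nu_t\notin\mathcal U\}$ has density zero. Every periodic trajectory $t\mapsto\nu_t$ is constant.*

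By a *random ray* we mean a random infinite self-avoiding path $\Gamma=(\Gamma_0,\Gamma_1,\dots)$ in $K$ whose starting point takes finitely many values. The symbols $\mathbb P$ and $\mathbb E$ refer to $\Gamma$.

**Proposition 1.** *The model (4) has a stationary measure $\nu$ such that, for every random ray,*
$$\mathbb E\big|\nu(\omega_{\Gamma_0}-p^1_{\Gamma_0})\big|\le C\Big(\sum_{x\in S}\varepsilon_x\Big)^{1/2}\Big(\sum_{e\in E(K)}\mathbb P(e\in\Gamma)^2\Big)^{1/2},$$
*where $C=C(\Delta,r,M)$.*

When the right-hand side is below $\gamma$, Eqs. (5) and (6) show that $\nu$ is not Gibbs.

**Theorem 3.** *There are $R$ and $c>0$, depending only on $\Delta,r,M$, with the following property. For every finite nonempty $W$, some stochastic Ising model of range $R$ has a stationary measure $\nu$ with*
$$D(W^+;\nu)\ge c\operatorname{Cap}(W),\qquad W^+=\{x:d(x,W)\le2R\}.$$

### 4.3 How Small the Rates Must Be

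On $\mathbb Z^d$ we write $|x|$ for the $\ell^1$ norm. Let $\mathsf C_{xy}$ be the largest change in the Gibbs conditional probability of $\sigma_x=1$ caused by flipping the spin at $y\ne x$, and let $\mathsf C_{xx}=0$. *Dobrushin's condition* is $\sup_x\sum_y\mathsf C_{xy}\le\kappa$ for some $\kappa\in(0,1)$. It implies that the Gibbs measure is unique.

**Theorem 4.** *Let $G=\mathbb Z^d$ with $d\ge3$, let $\alpha\ge0$, and consider stochastic Ising models satisfying*
$$\inf_{x,\sigma}\,(1+|x|)^\alpha c_x(\sigma)>0.\tag{7}$$

*(i) If $\alpha>2$, then for every potential some such model has a non-Gibbs stationary measure. Its rates are those of the heat bath outside a set of sites of density zero.*

*(ii) If $\alpha<2$ and Dobrushin's condition holds, then the Gibbs measure is the only stationary measure of every such model.*

## 5 EXAMPLES

**The Ising Model on $\mathbb Z^d$.** Take the nearest-neighbour potential with any inverse temperature $\beta\ge0$ and any field. Some stochastic Ising model for it has a non-Gibbs stationary measure exactly when $d\ge3$. If also $2d\tanh\beta<1$, Dobrushin's condition holds, and Theorem 4 locates the transition in Eq. (7) at $\alpha=2$.

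**Recurrent Graphs.** Theorem 1(i) needs no assumption on volume growth or on the sizes of cutsets. For example, it applies to almost every local limit of finite planar graphs with uniformly bounded degrees, since these limits are recurrent (Benjamini and Schramm, 2001).

**Wedges.** For nondecreasing $w:\mathbb N\to\{1,2,\dots\}$, the wedge $\{x\in\mathbb Z^3:|x_3|\le w(|x_1|)\}$ is transient if and only if $\sum_{n\ge1}1/(nw(n))<\infty$ (Lyons, 1983). So stationarity characterises Gibbs measures for thickness $w(n)\asymp\log n$, and can fail to do so for $w(n)\asymp(\log n)^2$.

## 6 CONCLUSIONS AND DIRECTIONS FOR FURTHER WORK

For every bounded finite-range potential, the equations $\nu(\mathcal Lf)=0$ characterise the Gibbs measures for all choices of rates precisely on recurrent graphs. On transient graphs, capacity measures how far the characterisation can fail.

Theorem 4(ii) shows that under Dobrushin's condition on $\mathbb Z^d$ no example can have rates bounded below. It would be useful to have a geometric criterion for uniformly positive rates at low temperature. The case in which both the potential and the finite-range rates are translation invariant also lies beyond our construction.

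---

# Supplementary Material

## A Proofs and Additional Lemmas

The constants $C$ and $c$ may change from line to line. On a finite set of sites the rates are bounded below. Hence $\nu_t$ gives positive mass to every cylinder when $t>0$, and so does every stationary measure.

For $u:\{0,1\}^\Lambda\to\mathbb R$, pairing $\eta$ with $\eta^x$ gives
$$\nu(\mathcal Lu)=-\sum_{x\in\Lambda}I_x(u),\qquad I_x(u)=\sum_{\{\eta,\eta^x\}}\big(q_x(\eta)-q_x(\eta^x)\big)\big(u(\eta)-u(\eta^x)\big).\tag{8}$$

### Proof of Theorem 2

We must bound the time average of $D(W;\nu_t)$ by $C\operatorname{Cap}(W)$. The first lemma controls the boundary terms without a lower bound on the rates.

**Lemma 1.** *Suppose $\nu_\Lambda>0$, and let $u=\log\nu_\Lambda+\sum_{A\subset\Lambda}\Phi_A$. Then $I_x(u)=D_x^\Lambda$ for $x\in\Lambda^\circ$, and*
$$I_x(u)\ge-(1+M)\min\big\{1,(D_x^\Lambda)^{1/2}\big\}\qquad\text{for }x\in\partial\Lambda.$$

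*Proof.* For a pair $\{\eta,\eta^x\}$, let $p,p'$ be its masses under $\nu_\Lambda$, labelled so that $p\ge p'$. Let $q,q'$ be the corresponding values of $q_x$. Then $q\le p$ and $q'\le p'$.

If $x\in\Lambda^\circ$, Eq. (1) shows that the difference of $u$ across the pair is $\log(q/q')$. This gives the first claim.

In general the difference is $\log(p/p')+h$ with $|h|\le M$. The product $(q-q')\log(p/p')$ is negative only if $q'>q$. Its absolute value is then at most $p'\log(p/p')\le p$. By Eq. (2) and $\log t\le\sqrt t$, it is also at most
$$\sqrt{p'\psi(q,q')}\,\log(p/p')\le\sqrt{p\,\psi(q,q')}.$$
Similarly, $|(q-q')h|\le M\min\{p,\sqrt{p\,\psi(q,q')}\}$. Sum over pairs, using $\sum p\le1$ and the Cauchy–Schwarz inequality. ∎

*Step 1: free energy balance.* Let $\mathcal F(t)=\nu_t(u_t)$, where $u_t$ is the function of Lemma 1 for $\nu_t$. Then $\mathcal F$ is continuous on $[0,\infty)$, its oscillation is at most $(1+M)|\Lambda|$, and $\mathcal F'(t)=\nu_t(\mathcal Lu_t)$ for $t>0$. Write $\langle\cdot\rangle$ for the time average over $[0,T]$. Eq. (8), Lemma 1 and Jensen's inequality give
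$$\sum_{x\in\Lambda^\circ}\langle D_x^\Lambda\rangle\le(1+M)\Big(\frac{|\Lambda|}T+\sum_{x\in\partial\Lambda}\min\big\{1,\langle D_x^\Lambda\rangle^{1/2}\big\}\Big).\tag{9}$$

*Step 2: a slowly varying test function.* An edge lies on at most $2k\Delta^{k-1}$ directed paths of length $k$. Applying the Cauchy–Schwarz inequality along geodesics, every function $\chi$ therefore satisfies
$$\sum_{x,y:\,d(x,y)=k}(\chi(x)-\chi(y))^2\le2k^2\Delta^k\mathcal E(\chi).\tag{10}$$
Take $\chi$ as in the definition of $\operatorname{Cap}(W)$. Put $\theta=1/(2\Delta)$ and
$$\varphi(x)=\max_y\theta^{d(x,y)}\chi(y),\qquad m_x=\min_{B(x,R)}\varphi.$$
Then $0<\varphi\le1$, $\varphi=1$ on $W$, and $m_x\ge\theta^R\varphi(x)$. Also
$$0\le\varphi(x)-\chi(x)\le\max_y\theta^{d(x,y)}\big(\chi(y)-\chi(x)\big).$$
By Eq. (10), $\|\varphi-\chi\|_2^2\le C\mathcal E(\chi)$. Hence $\varphi\in\ell^2(V)$ and $\mathcal E(\varphi)\le C\mathcal E(\chi)$. Applying Eq. (10) to $\varphi$ now gives
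$$\sum_x\Big(\frac{\varphi(x)^2-m_x^2}{m_x}\Big)^2\le4\theta^{-2R}\sum_x(\varphi(x)-m_x)^2\le C\mathcal E(\chi).\tag{11}$$

*Step 3: integration over level sets.* For $s\in(0,1)$, the set $\Lambda_s=\{\varphi^2>s\}$ is finite. We have $x\in\Lambda_s^\circ$ exactly when $s<m_x^2$, and $x\in\partial\Lambda_s$ exactly when $m_x^2\le s<\varphi(x)^2$. Put
$$A_x=\int_0^{m_x^2}\langle D_x^{\Lambda_s}\rangle\,ds,\qquad A=\sum_xA_x.$$
Since $D_x^{\Lambda_s}$ is nonincreasing in $s$, we have $\langle D_x^{\Lambda_s}\rangle\le A_x/m_x^2$ whenever $x\in\partial\Lambda_s$. Integrating Eq. (9) over $s$ yields
$$A\le(1+M)\Big(\frac{\|\varphi\|_2^2}T+\sum_x\big(\varphi(x)^2-m_x^2\big)\min\Big\{1,\frac{\sqrt{A_x}}{m_x}\Big\}\Big).$$
The first entry of the minimum shows that $A<\infty$. The second, with Eq. (11), gives $A\le C\|\varphi\|_2^2/T+C\sqrt{A\,\mathcal E(\chi)}$. Thus
$$A\le C\|\varphi\|_2^2/T+C\mathcal E(\chi).$$
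For $x\in W^\circ$ we have $m_x=1$, and every $\Lambda_s$ contains $W$. Hence $A\ge\langle D(W;\nu_t)\rangle$. Let $T\to\infty$ and take the infimum over $\chi$. ∎

### Proof of Corollary 1

The functions $D(W;\cdot)$ are lower semicontinuous and nondecreasing in $W$, and they vanish simultaneously only at Gibbs measures. The complement of $\mathcal U$ is compact. So there are $W$ and $c>0$ with $D(W;\cdot)\ge c$ outside $\mathcal U$. Theorem 2 with $\operatorname{Cap}(W)=0$ gives the first claim.

A periodic trajectory through a non-Gibbs law would, by continuity, spend a positive fraction of time outside some such $\mathcal U$. A periodic trajectory therefore consists of Gibbs measures, which are stationary. ∎

### Proof of Proposition 1

We need to compare the creation of a particle at the two ends of a long path, with a constant that does not depend on its length.

**Lemma 2.** *Let $L\ge1$, and let $P$ be a product law on $\{0,1\}^{\{0,\dots,L\}}$ with odds $z_i=P(\xi_i=1)/P(\xi_i=0)\in[e^{-B},e^B]$. Let $F_i$ flip coordinate $i$, and let $X_{ij}$ exchange coordinates $i$ and $j$. Then every function $g$ satisfies, in $L^2(P)$,*
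$$\|g\circ F_0-g\|\le C(B)\Big(\|g\circ F_L-g\|+\sum_{i=0}^{L-1}\|g\circ X_{i,i+1}-g\|\Big).$$

*Proof.* Replacing $z_0$ and $z_L$ by $e^B$ changes $P$ by a bounded factor. So we may assume that the two end sites have the largest odds.

Write $\xi+i$ for $\xi$ with a particle added at the empty site $i$, and put
$$\rho(i,j)^2=\sum_{\xi:\,\xi_i=\xi_j=0}P(\xi)\big(g(\xi+i)-g(\xi+j)\big)^2=\frac{\|g\circ X_{ij}-g\|^2}{z_i+z_j}.$$
We claim that, for distinct $i,j,k$,
$$\rho(i,j)\le\rho(i,k)+\rho(k,j)\qquad\text{if }z_k\le\min(z_i,z_j).\tag{12}$$
For $\xi$ with $\xi_i=\xi_j=0$, write $g(\xi+i)-g(\xi+j)=U(\xi)+U'(\xi)$ as follows.

- If $\xi_k=0$, take $U=g(\xi+i)-g(\xi+k)$ and $U'=g(\xi+k)-g(\xi+j)$.
- If $\xi=\zeta+k$, take $U=g(\zeta+j+i)-g(\zeta+j+k)$ and $U'=g(\zeta+i+k)-g(\zeta+i+j)$.

Each $U(\xi)$ is one of the differences in $\rho(i,k)^2$, namely the one indexed by $\xi$ in the first case and by $\zeta+j$ in the second. These indices are all distinct, and $P(\zeta+k)\le P(\zeta+j)$. Hence $\sum P(\xi)U(\xi)^2\le\rho(i,k)^2$. In the same way, $\sum P(\xi)U'(\xi)^2\le\rho(k,j)^2$. Minkowski's inequality proves Eq. (12).

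Now consider an interval whose two ends have odds at least as large as all its interior odds. Split it at an interior site of largest odds. Eq. (12) applies, and both parts have the same property. By induction,
$$\rho(0,L)\le\sum_{i=0}^{L-1}\rho(i,i+1).$$

Finally, $F_0\xi=F_LX_{0L}\xi$ if $\xi_0\ne\xi_L$, and $F_0\xi=X_{0L}F_L\xi$ otherwise. The bijections $F_L$ and $X_{0L}$ change $P$ by bounded factors. So $\|g\circ F_0-g\|\le C(\|g\circ F_L-g\|+\|g\circ X_{0L}-g\|)$, and the lemma follows. ∎

*Step 1: a finite system with a reservoir.* Fix $o\in N$ and $n\ge R$. Freeze all spins outside $\Lambda=B(o,2n)$ at 0. On $\{0,1\}^\Lambda$ define
$$\pi(\sigma)\propto\exp\Big(-\sum_{A\cap\Lambda\ne\emptyset}\Phi_A(\sigma)+\sum_v\omega_v(\sigma)\Big).$$
Only finitely many terms are nonzero. With $B=M+\Delta_K+1$,
$$\pi(\sigma^x)/\pi(\sigma)=e^{-\nabla_xH+\delta_x}\in[e^{-B},e^B].$$
Let $\tilde c_x=c_x$ for $x\in B(o,n)$. On the *reservoir* $\Lambda\setminus B(o,n)$, let $\tilde c_x=(1+e^{\nabla_xH-\delta_x})^{-1}$. The finite chain with rates $\tilde c_x$ is irreducible. Write its stationary law as $\nu^{(n)}=f\pi$, and put $g=\sqrt f$.

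Let $\nu$ be a subsequential weak limit of $\nu^{(n)}$. For local $u$ we have $\nu^{(n)}(\mathcal Lu)=0$ for all large $n$. So $\nu$ is stationary for the model (4).

*Step 2: an energy bound.* Call a flip at $x\in\Lambda$ *fast* if $x$ is in the reservoir or $\delta_x=0$. The reverse of a fast flip is fast. Fast flips satisfy detailed balance for $\pi$ and have rate at least $(1+e^B)^{-1}$. Put
$$J_x=\pi\big(\mathbf 1\{\text{the flip at }x\text{ is fast}\}\,(\nabla_xg)^2\big).$$
Stationarity gives $\sum_{x\in\Lambda}\pi(f\,\tilde c_x\nabla_x\log f)=0$. By detailed balance and Eq. (2), the fast flips at $x$ contribute at most $-2J_x/(1+e^B)$ to this sum. Since $f(\sigma)\log(f(\sigma^x)/f(\sigma))\le f(\sigma^x)$, the remaining flips at $x\in S$ contribute at most
$$\varepsilon_x\sum_\sigma\pi(\sigma)f(\sigma^x)\le e^B\varepsilon_x.$$
Therefore, uniformly in $n$,
$$\sum_{x\in\Lambda}J_x\le C\sum_{x\in S}\varepsilon_x.\tag{13}$$
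For an edge $e=uv$ of $K$, let $J(e)$ be the sum of $J_x$ over the sites of $\Lambda$ in the cells of $N[u]\cup N[v]$. Then $\sum_eJ(e)\le C\sum_xJ_x$.

*Step 3: exchanges are products of fast flips.* Let $F_v$ flip the selected spin of cell $v$, and let $X_{uv}$ exchange the selected spins of cells $u$ and $v$. Norms are now in $L^2(\pi)$. Suppose that $e=uv$ is an edge of $K$ and that the cells of $N[u]$ lie in $\Lambda$. We claim that
$$\|g\circ X_{uv}-g\|^2\le CJ(e).\tag{14}$$
Given $\sigma$, let $\omega'$ be $\omega(\sigma)$ with its entries at $u$ and $v$ exchanged. Perform the following flips.

1. For each $w\in N[u]$, set the spare spin of cell $w$ to $\omega'_w$.
2. Flip $s_u$. This switches the selected site in exactly the cells of $N[u]$, and so replaces $\omega$ by $\omega'$.
3. For each $w\in N[u]$, set the new spare spin to $\omega'_w$.
4. Flip $s_u$ back. This leaves $\omega'$ unchanged.
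5. Restore the spare spins to their values in $\sigma$.

The result is $X_{uv}\sigma$. No flip changes the particle number, so all are fast. There are at most $3(\Delta_K+1)+2$ flips, all within the cells of $N[u]$. Hence each intermediate configuration has $\pi$-mass comparable to $\pi(\sigma)$, and arises from boundedly many $\sigma$. Telescoping and the Cauchy–Schwarz inequality give Eq. (14).

*Step 4: transport along the ray.* Take $n$ so large that all possible values of $\Gamma_0$ lie in $B(o,n)$. Fix a realisation of $\Gamma$, and let $L\ge1$ be the first index with $d(o,\Gamma_L)>n+2$. As $n\ge4\ell+4$, the cells of $N[\Gamma_i]$ lie in $\Lambda$ for all $i\le L$. The cell of $\Gamma_L$ lies in the reservoir, so
$$\|g\circ F_{\Gamma_L}-g\|^2\le J(\Gamma_{L-1}\Gamma_L).$$

Condition $\pi$ on all the spins $\sigma(s_v)$, which determine the selected sites. Condition further on every spin except the selected spins of cells $\Gamma_0,\dots,\Gamma_L$. Different cells are at distance greater than $r$, so the remaining spins are independent, with odds $e^{1-h_v}\in[e^{-B},e^B]$.

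Apply Lemma 2 conditionally and take the $L^2$ norm over the conditioning. Minkowski's inequality and Eq. (14) give
$$\|g\circ F_{\Gamma_0}-g\|\le C\sum_{e\in\Gamma}\sqrt{J(e)}.\tag{15}$$

For $v=\Gamma_0$, the function $p_v^1$ is the conditional probability under $\pi$ that the selected spin equals 1, given all other spins. Hence
$$\big|\nu^{(n)}(\omega_v-p_v^1)\big|\le\pi\big(|f\circ F_v-f|\big)\le(1+e^{B/2})\,\|g\circ F_v-g\|.$$
Combining this with Eq. (15) and averaging over $\Gamma$,
$$\mathbb E\big|\nu^{(n)}(\omega_{\Gamma_0}-p^1_{\Gamma_0})\big|\le C\sum_e\mathbb P(e\in\Gamma)\sqrt{J(e)}.$$
The Cauchy–Schwarz inequality and Eq. (13) give the claimed bound for $\nu^{(n)}$. The left-hand side involves finitely many local functions, so the bound passes to $\nu$. ∎

### Proof of Theorem 1

Part (i) follows from Theorem 2, since all capacities vanish. For part (ii) we use the standard representation of a current by random paths; see Lyons and Peres (2016, Chapters 2 and 3).

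Let $A\subset N$ be finite and nonempty. Let $\chi_A(v)$ be the probability that simple random walk on $K$, started at $v$, ever visits $A$. Put $i(v,w)=\chi_A(v)-\chi_A(w)$ for adjacent $v,w$, and $a(v)=\sum_wi(v,w)$. Then $0\le a\le\Delta_K$, the function $a$ vanishes off $A$, and
$$\sum_va(v)=\sum_{e\in E(K)}i(e)^2=\operatorname{Cap}_K(A).$$

**Lemma 3.** *There is a random ray with $\mathbb P(\Gamma_0=v)=a(v)/\operatorname{Cap}_K(A)$ and $\sum_e\mathbb P(e\in\Gamma)^2\le1/\operatorname{Cap}_K(A)$.*

*Proof.* Start from the given law, and step from $v$ to $w$ with probability proportional to $i(v,w)^+$. The outflow $\sum_wi(v,w)^+$ equals $a(v)$ plus the inflow, so the path never stops. It is self-avoiding because $\chi_A$ strictly decreases along it.

By induction on $m$, the probability of visiting $v$ within $m$ steps is at most the outflow at $v$ divided by $\operatorname{Cap}_K(A)$. Hence $\mathbb P(e\in\Gamma)\le|i(e)|/\operatorname{Cap}_K(A)$. ∎

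Take this ray for $A=\{o\}$, and let $\Gamma^{(m)}=(\Gamma_m,\Gamma_{m+1},\dots)$. Each $\Gamma^{(m)}$ is a random ray. For every edge, $\mathbb P(e\in\Gamma^{(m)})$ decreases to 0. By dominated convergence, $\sum_e\mathbb P(e\in\Gamma^{(m)})^2\to0$.

Proposition 1, applied to $\Gamma^{(m)}$ with $m$ large, gives a vertex $v$ with $|\nu(\omega_v-p_v^1)|<\gamma$. By Eq. (5), $\nu(\omega_v-p_v^0)>0$. So $\nu$ violates Eq. (6) and is not Gibbs. ∎

### Proof of Theorem 3

We must find a stationary measure with dissipation at least $c\operatorname{Cap}(W)$ in $W^+$. If $G$ is recurrent, any Gibbs measure will do. Otherwise take $G'=G$, $A=\iota(W)$, $Q=\operatorname{Cap}_K(A)$ and the ray of Lemma 3.

Let $0<\tau\le1/\Delta_K$. For each $v$ with $a(v)>0$, set $\varepsilon_x=\tau a(v)$ at both $y_v^0$ and $y_v^1$. Choose the remaining $\varepsilon_x$ with sum at most $\tau Q$. Then $\sum_{x\in S}\varepsilon_x\le3\tau Q$.

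Let $\nu$ be given by Proposition 1, and put $t_v=\nu(\omega_v-p_v^0)$. By Eq. (5) and Lemma 3,
$$\mathbb E\,t_{\Gamma_0}\ge\gamma-C\sqrt{3\tau}\ge\gamma/2$$
for a suitable $\tau=\tau(\Delta,r,M)$.

Suppose $a(v)>0$. The sites $y_v^0,y_v^1$ belong to $(W^+)^\circ$, and $j_v$ is determined by the spins in $W^+$. In the dissipation at these two sites, keep only the pairs in which the flipped site is the selected one. Subadditivity and Eq. (2) give
$$D^{W^+}_{y_v^0}+D^{W^+}_{y_v^1}\ge\tau a(v)\,\psi\Big(\nu\big(\omega_v(1-p_v^0)\big),\,\nu\big((1-\omega_v)p_v^0\big)\Big)\ge\tau a(v)\,t_v^2.$$
Summing over $v$,
$$D(W^+;\nu)\ge\tau Q\,\mathbb E\,t_{\Gamma_0}^2\ge\tau Q\gamma^2/4.$$
Eq. (3) completes the proof. ∎

### Proof of Theorem 4

*Part (i).* Choose $0<\vartheta<\min(1,\alpha-2)$. Let $G'\subset\mathbb Z^3\subset\mathbb Z^d$ be the wedge of Section 5 with $w(n)=\lceil(1+n)^\vartheta\rceil$. It is transient, and it has $O(n^{2+\vartheta})$ points of norm at most $n$. The set $S$ lies within distance 2 of $G'$. Hence $S$ has density zero and $\varepsilon_x=(1+|x|)^{-\alpha}$ is summable over $S$. Since $b_x\ge(1+e^M)^{-1}$, the model (4) satisfies Eq. (7). Theorem 1(ii) applies.

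*Part (ii).* Let $\mu$ be the Gibbs measure and let $\nu$ be stationary. Put $B_n=B(0,n)$ and $\Sigma(n)=D(B_n;\nu)$. Theorem 2 gives $\Sigma(n)\le Cn^d$. We show that $\Sigma$ grows faster than any polynomial unless it vanishes.

For large $n$, put $k=\lceil(\log n)^2\rceil$, $\Lambda=B_n$, $\Lambda'=B_{n+k+R}$ and
$$Y=\sum_{n-R<|y|\le n+k}D_y^{\Lambda'}\le\Sigma(n+k+R)-\Sigma(n).$$
Write $Z_y=e^{-\nabla_yH}$. For $y$ in the range of this sum, define
$$\mathcal H_y^2=\sum_{\zeta\in\{0,1\}^{\Lambda'}}\Big(\sqrt{\nu_{\Lambda'}(\zeta^y)}-\sqrt{Z_y(\zeta)\,\nu_{\Lambda'}(\zeta)}\Big)^2.$$
By Eq. (1), each summand equals $\big(\sqrt{q_y(\zeta^y)}-\sqrt{q_y(\zeta)}\big)^2/c_y(\zeta^y)$. Eqs. (2) and (7) therefore give
$$\sum_y\mathcal H_y^2\le Cn^\alpha Y.\tag{16}$$

*Step 1: the boundary terms.* Apply Eq. (8) with $u=\log(\nu_\Lambda/\mu_\Lambda)$. Again $I_x(u)=D_x^\Lambda$ on $\Lambda^\circ$, so $\Sigma(n)=-\sum_{x\in\partial\Lambda}I_x(u)$.

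For $x\in\partial\Lambda$, put $w_x(\eta)=\mu(Z_x\mid\eta)=\mu_\Lambda(\eta^x)/\mu_\Lambda(\eta)$ and $\tilde w_x(\eta)=\nu(Z_x\mid\eta)$. Both lie in $[e^{-M},e^M]$.

Label a pair so that $u(\eta^x)\ge u(\eta)$. Its term in $I_x(u)$ is negative only if $q_x(\eta)>q_x(\eta^x)$. By Eq. (2) and $\log t\le2(\sqrt t-1)$, its absolute value is then at most
$$2e^{M/2}\sqrt{\psi\big(q_x(\eta),q_x(\eta^x)\big)}\ \Big|\sqrt{\nu_\Lambda(\eta^x)}-\sqrt{w_x(\eta)\,\nu_\Lambda(\eta)}\Big|.$$
If $w_x$ is replaced by $\tilde w_x$, the last factor has $\ell^2$ norm at most $\mathcal H_x$, by subadditivity of $(\sqrt a-\sqrt b)^2$. Hence
$$-I_x(u)\le C\,(D_x^\Lambda)^{1/2}\big(\mathcal H_x+\|\tilde w_x-w_x\|_{L^2(\nu)}\big).\tag{17}$$

*Step 2: comparison of conditional laws.* We use Dobrushin's comparison theorem (Georgii, 2011, Theorem 8.20) in the following form. Let $P$ be the Gibbs law on a finite set $U$ with some boundary condition, and let $P'$ be a strictly positive law on $\{0,1\}^U$. Let $\beta_y$ be the absolute difference of their conditional probabilities of $\sigma_y=1$ given the other spins. Then
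$$|P(Z)-P'(Z)|\le\sum_{z,y\in U}\|\nabla_zZ\|_\infty\sum_{j\ge0}(\mathsf C^j)_{zy}\,P'(\beta_y).$$
Since $\mathsf C$ has range $r$ and row sums at most $\kappa$, for $Z=Z_x$ the right-hand side is at most $C\sum_y\kappa^{|x-y|/r}P'(\beta_y)$.

Take $U=B_{n+k}\setminus B_n$ and $P=\mu(\cdot\mid\eta,\xi)$, where $\xi$ is a configuration on $\Lambda'\setminus B_{n+k}$. We make two choices of $P'$.

- For $P'=\mu(\cdot\mid\eta,\xi')$, we have $\beta_y=0$ unless $|y|>n+k-r$. Hence $|P(Z_x)-w_x(\eta)|\le C\kappa^{k/(2r)}$.
- For $P'=\nu(\cdot\mid\eta,\xi)$, regard $\beta_y$ as a function of $\zeta\in\{0,1\}^{\Lambda'}$. With $a=\nu_{\Lambda'}(\zeta)$, $b=\nu_{\Lambda'}(\zeta^y)$ and $z=Z_y(\zeta)$,
$$(a+b)\beta_y^2=\frac{(b-za)^2}{(a+b)(1+z)^2}\le\big(\sqrt b-\sqrt{za}\big)^2.$$
Hence $\nu(\beta_y^2)\le\mathcal H_y^2$.

Averaging over $\xi$ under $\nu(\cdot\mid\eta)$ and taking the $L^2(\nu)$ norm gives
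$$\|\tilde w_x-w_x\|_{L^2(\nu)}\le C\sum_{y\in U}\kappa^{|x-y|/r}\mathcal H_y+C\kappa^{k/(2r)}.\tag{18}$$

*Step 3: growth.* The kernel $\kappa^{|x-y|/r}$ is bounded on $\ell^2(\mathbb Z^d)$, and $\sum_{x\in\partial\Lambda}D_x^\Lambda\le Y\le Cn^d$. Sum Eq. (17) over $\partial\Lambda$ and use Eqs. (16) and (18):
$$\Sigma(n)\le C\sqrt Y\,\big(n^\alpha Y+n^d\kappa^{k/r}\big)^{1/2}\le Cn^{\alpha/2}Y+Cn^d\kappa^{k/(2r)}.$$
The last term tends to 0. If $\Sigma$ is not identically zero, it is eventually bounded below, so for all large $n$
$$\Sigma(n+k+R)\ge\big(1+cn^{-\alpha/2}\big)\Sigma(n).$$
Iterating from $n$ to $2n$ gives $\Sigma(2n)\ge\Sigma(n)\exp\big(cn^{1-\alpha/2}/(\log n)^2\big)$. As $\alpha<2$, this contradicts $\Sigma(2n)\le Cn^d$. Thus $\Sigma\equiv0$, the measure $\nu$ is Gibbs, and $\nu=\mu$. ∎
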